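# Equidistribution towards the Green currents: a sharp criterion in codimension one and exponential convergence in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$. We characterize the positive closed $(1,1)$-currents whose normalized pull-backs converge to the Green current. We then prove that the normalized pull-backs of a Zariski generic subvariety of any codimension converge exponentially fast, as conjectured by Dinh and Sibony. For curves we prove convergence under their precise genericity condition, which settles that form of the conjecture on $\mathbb P^3$.

## 1. Introduction

Let $F$ be a homogeneous lift of $f$, let $\omega$ be the Fubini–Study form of mass 1, and let $T=\lim d^{-n}f^{n*}\omega$. Subvarieties are closed and irreducible. A proper subvariety $Z$ is *totally invariant* if $f^{-\ell}(Z)=Z$ for some $\ell\ge1$. For a positive closed $(1,1)$-current $S$ of mass 1, put $S_n=d^{-n}f^{n*}S$. Let $\nu(S,Z)=\min_{z\in Z}\nu(S,z)$ be its generic Lelong number along $Z$.

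### Known results

**Bidegree $(1,1)$.** Necessary and sufficient conditions for $S_n\to T$ are known for $k=1$ (Brolin, Lyubich, Freire–Lopes–Mañé) and $k=2$ (Favre–Jonsson [FJ]). In higher dimension, sufficient conditions are due to Guedj [G], Dinh–Sibony [DS2] and Parra [P].

Parra's main theorem assumes that the normalizations of totally invariant subvarieties have at worst isolated quotient singularities. It gives a finite family such that $S_n\to T$ whenever $\nu(S,\cdot)$ vanishes on the family. He conjectured the converse. The linearity of totally invariant subvarieties is the subject of a recent preprint of Luo and Meng [LM]. Linearity makes Parra's hypothesis automatic, but does not by itself give the converse.

**Higher codimension.** Let $V$ be algebraic of pure codimension $p\ge 1$. Dinh and Sibony conjectured that
$$d^{-pn}f^{n*}[V]\longrightarrow(\deg V)\,T^p. \tag{1}$$
The conjecture has two forms.

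* **(I)** Convergence (1) holds exponentially fast for Zariski generic $V$ (see [T, Conjecture 1.1]).
* **(II)** Convergence (1) holds if $V$ meets every totally invariant subvariety properly [DS2, Conjecture 1.4].

Both are known for $p=1$ [DS2, T], for $p=k$ [DS1, DS4], and for Zariski generic $f$ [DS3]. For arbitrary $f$ and $1<p<k$, convergence is known for linear subspaces outside a pluripolar set of parameters [RS]. Ahn [A] proved exponential convergence for currents smooth near a certain invariant algebraic set. This covers $V$ only when $V$ avoids that set.

### New results

Call a proper subvariety $Z$ **exceptional** if there are $\ell\ge1$ and $\gamma>0$ such that $f^{-\ell}(Z)=Z$ and
$$\operatorname{ord}_x(P\circ F^{\ell n})\ge\gamma d^{\ell n}$$
for all $n\ge0$, all $x\in Z$ and all forms $P$ vanishing on $Z$. Let $\mathcal E$ be the family of exceptional subvarieties. Total invariance alone is weaker: the origin is totally invariant but not exceptional for $(z,w)\mapsto(2z+w^2,z^2)$.

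**Theorem A.** *The family $\mathcal E$ is finite, and*
$$S_n\to T\iff \nu(S,Z)=0\ \text{ for all }Z\in\mathcal E.$$
*More precisely, put $\nu_{\mathcal E}(S)=\max_{Z\in\mathcal E}\nu(S,Z)$, with $\max\emptyset=0$. There is $\gamma_0=\gamma_0(f)>0$ such that*
$$\gamma_0\,\nu_{\mathcal E}(S)\le\liminf_n\sup_x\nu(S_n,x)\le\limsup_n\sup_x\nu(S_n,x)\le(k+1)\,\nu_{\mathcal E}(S).$$

This is the equivalence Parra sought, for an intrinsic family and with no hypothesis on $f$. Proposition 3 deduces his conjecture for his own family when the totally invariant subvarieties are linear. Nothing else here uses linearity.

Let $\kappa_n(x)$ be the local degree of $f^n$ at $x$, and let $\kappa_{-n}(y)=\max_{f^n(x)=y}\kappa_n(x)$. These functions are Zariski upper semicontinuous. Dinh [D, Theorem 1.2] proved that $\kappa_-=\lim\kappa_{-n}^{1/n}$ exists, and that for $a>1$ the set $\{\kappa_-\ge a\}$ is proper, algebraic, and mapped onto itself by $f$. Put
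$$E_c=\{\kappa_-\ge d^c\},\qquad c=1,\dots,k.$$
Lemma 1 shows that $\operatorname{codim}E_c\ge c$. Below, a negative upper bound on a dimension means that the set is empty.

**Theorem B.** *There is $\theta=\theta(f)<1$ with the following property. Let $V$ have pure codimension $p$, where $1\le p\le k$, and suppose that*
$$\dim(V\cap E_c)\le\dim V-c\qquad(c=1,\dots,k). \tag{$*$}$$
*Then there is $C_V$ such that, for all $n$ and all $C^2$ test forms $\Phi$,*
$$\big|\langle d^{-pn}f^{n*}[V]-(\deg V)T^p,\Phi\rangle\big|\le C_V\,\theta^n\|\Phi\|_{C^2}.$$

Condition $(*)$ is Zariski open, and it holds for a general projective translate of any $V$. So Theorem B proves (I) for all $f$, $k$ and $p$. For $p=1$, Lemma 1 shows that $(*)$ says exactly that $V$ contains no totally invariant subvariety.

**Theorem C.** *Let $k\ge2$, and let $V$ be a curve meeting every totally invariant subvariety properly. Then (1) holds. Hence (II) holds on $\mathbb P^3$ in every codimension.*

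We do not prove (II) for $2\le p\le k-2$ when $(*)$ fails.

**Borrowed ideas.** The use of valuations, Jacobians and multiplier ideals in §3 follows the spirit of [FJ] and [P]. Lemma 1(c) is an argument of Dinh and Sibony. The Łojasiewicz arguments in Lemma 4 come from [DS4] and [T]. The main new tool, Proposition 5, is inspired by the inequality of de Fernex–Ein–Mustață between multiplicities and log canonical thresholds [dFEM].

**Conventions.** We normalize $dd^c\log|z|=\delta_0$. Distances are chordal, hence at most 1, and $\operatorname{dist}(x,\emptyset)=1$. For an algebraic set $A$ put
$$a_A=1-\log\operatorname{dist}(\cdot,A)\ge1.$$
We use Łojasiewicz's inequality in the following form. If $\varphi,\psi\ge0$ are continuous semialgebraic functions on a compact semialgebraic set, and $\psi$ vanishes wherever $\varphi$ does, then $\psi^M\le C\varphi$ for some $M,C$. In particular,
$$\min(a_A,a_{A'})\le C\,a_{A\cap A'}. \tag{2}$$

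## 2. The sets $E_c$

**Lemma 1.**

(a) *There are $\lambda\in(1,d)$ and $N\ge1$ such that $\kappa_{-N}\le\lambda^{cN}$ outside $E_c$, for every $c$.*

(b) *We have $\operatorname{codim}E_c\ge c$. The components of $E_c$ of codimension $c$ are exactly the totally invariant subvarieties of codimension $c$.*

(c) *There are positive numbers $\varepsilon_m\to0$ with the following property. If $y$ lies in no totally invariant subvariety of codimension $\ge c$, then at most $\varepsilon_md^{km}$ points of $f^{-m}(y)$, counted with multiplicity, lie in $E_c$.*

*Proof.* (a) Each $y\notin E_c$ satisfies $\kappa_{-n}(y)<d^{cn}$ for some $n$. These conditions are Zariski open, so by Noetherianity we may take $n$ bounded. Local degrees are integers, so for this $n$ we have $\kappa_{-n}(y)\le\lambda_0^{cn}$ with a uniform $\lambda_0\in(1,d)$. The complement of $E_c$ is backward invariant. Cutting backward orbits into such blocks gives
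$$\kappa_{-n}\le C\lambda_0^{cn}\quad\text{outside }E_c,\text{ for all }n. \tag{3}$$
Take $\lambda\in(\lambda_0,d)$ and $N$ large.

(b) Since $f(E_c)=E_c$, some $f^\ell$ maps each component onto itself. Let $Z$ be a component, and let $e$ be the generic value of $\kappa_\ell$ on $Z$. Let $Z'\subsetneq Z$ consist of the points where $\kappa_\ell>e$ or which lie on another component. Choose $y\in Z\setminus\bigcup_{n\ge0}f^{\ell n}(Z')$.

As long as a backward $f^\ell$-orbit of $y$ stays in $E_c$, it stays in $Z\setminus Z'$. So (3) gives $\kappa_{-\ell n}(y)\le C\max(e,\lambda_0^{c\ell})^n$. Since $y\in E_c$, we get $e\ge d^{c\ell}$.

The map $f^\ell|_Z$ has degree $d^{\ell\dim Z}$, so $e\,d^{\ell\dim Z}\le d^{\ell k}$. Every component of $f^{-\ell}(Z)$ maps onto $Z$, so equality holds exactly when $f^{-\ell}(Z)=Z$. Thus $\operatorname{codim}Z\ge c$, and equality forces total invariance. Conversely, for a totally invariant $Z$ of codimension $c$, the same count gives $e=d^{c\ell}$, so $Z\subset E_c$.

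(c) The sets $\{y:f^{-n}(y)\subset E_c\}$ are algebraic, because $f^n$ is Zariski open, and they decrease with $n$. So they equal a fixed set $X$ for $n\ge n_0\ge1$, and $f^{-1}(X)\subset X$. The decreasing sequence $f^{-n}(X)$ stabilizes, and surjectivity gives $f^{-1}(X)=X$. The components of $X$ are therefore totally invariant, of codimension $\ge c$.

If $y\notin X$, then no preimage of $y$ lies in $X$, and some point of $f^{-n_0}(y)$ lies outside $E_c$. Since the complement of $E_c$ is backward invariant, $\varepsilon_m=(1-d^{-kn_0})^{\lfloor m/n_0\rfloor}$ works. ∎

In particular, $\mathcal E$ is finite.

## 3. Proof of Theorem A

The chain rule and Cramer's rule express $\det DF^n\cdot(\partial_iP)\circ F^n$ as a polynomial combination of the derivatives of $P\circ F^n$. Since $\deg\det DF^n=(k+1)(d^n-1)$, every form $P$ satisfies
$$\operatorname{ord}_x\big((\partial_iP)\circ F^n\big)\ge\operatorname{ord}_x(P\circ F^n)-(k+1)d^n. \tag{4}$$

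**Proposition 2.** *Let $\mathfrak a\ne0$ be a homogeneous ideal and let $\varepsilon>0$. Suppose that for infinitely many $n$ there is a point $x_n$ with $\operatorname{ord}_{x_n}(P\circ F^n)\ge\varepsilon d^n$ for all forms $P\in\mathfrak a$. Then the zero set of $\mathfrak a$ contains an exceptional $Z$, and $f^n(x_n)\in Z$ for some $n$.*

*Proof.* Fix a nonprincipal ultrafilter on this set of integers. For $j\ge0$ and a nonzero form $P$, take the limit along the ultrafilter:
$$v_j(P)=\lim_n d^{-(n-j)}\operatorname{ord}_{x_n}(P\circ F^{n-j})\in[0,\deg P].$$
Put $v_j(0)=\infty$. Each $v_j$ satisfies the valuation axioms on forms. By the definition and (4),
$$v_j(P\circ F^j)=d^jv_0(P),\qquad v_j(\partial_iP)\ge v_j(P)-(k+1). \tag{5}$$

The forms with $v_j>0$ span a homogeneous prime ideal $\mathfrak p_j$. It omits some coordinate, so it defines a nonempty subvariety $Z_j$. By (5), $f^j(Z_j)=Z_0=:Z$. Since $\mathfrak a\subset\mathfrak p_0$, the subvariety $Z$ lies in the zero set of $\mathfrak a$ and has codimension $q\ge1$. As $\mathfrak p_0$ is finitely generated, $f^n(x_n)\in Z$ for some $n$, and there is $\gamma>0$ with $v_0\ge(k+1)\gamma$ on all forms in $\mathfrak p_0$.

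Let $z\in Z_j$ and let $Q\neq0$ be a form. Some derivative of $Q$ of order $\operatorname{ord}_zQ$ is nonzero at $z$, so it has $v_j=0$. By (5), $v_j(Q)\le(k+1)\operatorname{ord}_zQ$. Taking $Q=P\circ F^j$ gives
$$\operatorname{ord}_z(P\circ F^j)\ge\gamma d^j\qquad(z\in Z_j,\ P\in\mathfrak p_0). \tag{6}$$

Let $y$ be a smooth point of $Z$, and pick $z\in Z_j$ with $f^j(z)=y$. Take local coordinates at $y$, of which $q$ come from forms in $\mathfrak p_0$. The local degree of a finite germ is at least the product of the orders of its components. Hence $\kappa_j(z)\ge(\gamma d^j)^q$.

It follows that $Z\subset E_q$. By Lemma 1(b), $f^{-\ell}(Z)=Z$ for some $\ell$. Then $Z_{\ell j}=Z$ for all $j$, and (6) says that $Z$ is exceptional. ∎

*Proof of Theorem A.* Guedj [G, Theorem 1.4] proved that $S_n\to T$ if and only if $\sup_x\nu(S_n,x)\to0$. So it suffices to prove the inequalities. Write $S=\omega+dd^cu$.

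*Lower bound.* Let $Z\in\mathcal E$. The Schwarz lemma for psh functions, applied at each point of $Z$, gives
$$u\le\nu(S,Z)\log\operatorname{dist}(\cdot,Z)+O(1).$$
Choose $x\in Z$ such that $f^{\ell n}(x)$ is a smooth point of $Z$. The definition of exceptional then gives $\nu(S_{\ell n},x)\ge\gamma\,\nu(S,Z)$. For the remaining times, use $\nu(S_{n+1},x)\ge d^{-1}\nu(S_n,f(x))$.

*Upper bound.* Suppose that $\sigma=\limsup_n\sup_x\nu(S_n,x)>0$, and take $t>(k+1)/\sigma$. Let $\mathcal I$ be the sheaf of germs $\phi$ with $|\phi|^2e^{-2tu}$ locally integrable. It is coherent by Nadel's theorem. By Skoda's theorem, its zero set lies in $\{\nu(S,\cdot)\ge1/t\}$. By GAGA it is defined by a nonzero homogeneous ideal $\mathfrak a$.

For $\phi\in\mathcal I_{f^n(x)}$, a change of variables shows that
$$|\phi\circ f^n|^2\,|\operatorname{Jac}f^n|^2\,e^{-2tu\circ f^n}$$
is integrable near $x$. Since $u\circ f^n(z)\le d^n\nu(S_n,x)\log|z-x|+O(1)$, we get
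$$\operatorname{ord}_x(\phi\circ f^n)+(k+1)(d^n-1)+k>t\,d^n\nu(S_n,x).$$
Thus Proposition 2 applies to $\mathfrak a$. It gives $Z\in\mathcal E$ with $\nu(S,Z)\ge1/t$. Let $t$ decrease to $(k+1)/\sigma$. ∎

### Parra's family

Suppose for this subsection that all totally invariant subvarieties are linear. Pass to an iterate so that each of them satisfies $f^{-1}(X)=X$. For such an $X$, or for $X=\mathbb P^k$, put
$$J_X=\bigcup_{\delta>0}\bigcap_{n\ge1}\{x\in X:\operatorname{ord}_x\operatorname{Jac}(f^n|_X)\ge\delta d^n\}.$$
Parra's family is obtained by starting from $\mathbb P^k$ and repeatedly passing from $X$ to the components of $J_X$.

**Proposition 3.** *Under this assumption, every proper member of Parra's family is exceptional. Hence $S_n\to T$ implies that $\nu(S,\cdot)$ vanishes on his family.*

*Proof.* Along an exceptional subvariety of $f|_X$, some local component of $f^n|_X$ vanishes to order at least $\gamma d^n$. So that subvariety lies in $J_X$. Conversely, let $x\in J_X$. By the chain rule, Proposition 2 applies on $X$ with $x_n=x$ and $\mathfrak a$ generated by the Jacobian form. So $x$ lies in an exceptional subvariety of $f|_X$. The components of $J_X$ are therefore exceptional for $f|_X$.

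It remains to show that if $X$ is exceptional for $f$ and $Z$ is exceptional for $f|_X$, then $Z$ is exceptional for $f$. We may take $\ell=1$ and a common $\gamma\le1$. Choose coordinates $(z,w)$ with $X=\{w=0\}$. The $z$-component of $F$ is $F_X(z)+R(z,w)$, where the entries of $R$ lie in the ideal $(w)$. For a form $P(z)$ put
$$\chi(P)=\inf_{n\ge0}d^{-n}\operatorname{ord}_Z(P\circ F_X^n).$$
Then $\chi(P\circ F_X)\ge d\chi(P)$, and $\chi(\partial_iP)\ge\chi(P)-(k+1)$ by (4).

Let $\varepsilon=\gamma/(d(k+1))$. We claim that $\operatorname{ord}_Z(P\circ F^n)\ge\varepsilon d^n\chi(P)$ for all forms $P(z)$. This is clear for $n=0$. Assume it for $n$, and expand
$$P\circ F=\sum_\alpha\big((\partial^\alpha P)\circ F_X\big)R^\alpha/\alpha!.$$
After composition with $F^n$, the term indexed by $\alpha$ has order along $Z$ at least
$$\varepsilon d^{n+1}\big(\chi(P)-(k+1)|\alpha|\big)+|\alpha|\gamma d^n=\varepsilon d^{n+1}\chi(P).$$
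This proves the claim. The ideal of $Z$ is generated by the $w_i$ and by forms $P(z)$ with $\chi(P)\ge\gamma$. So $Z$ is exceptional. ∎

## 4. A volume estimate on arbitrary subvarieties

Let $L\ge1$ be a Lipschitz constant for $f$.

**Lemma 4.** *There is $K=K(f)\ge d$ with the following property. For every finite morphism $h:\mathbb P^k\to\mathbb P^k$ there is $C_0\ge1$ such that the following holds for all $c$, all $m\ge1$ and all $\delta\in(0,\frac12]$. Put $G=h\circ f^m$. Let $U$ be a connected set containing a point $x$, with*
$$\operatorname{dist}(f^m(x),E_c)\ge\delta,\qquad\operatorname{diam}G(U)\le\delta^{C_0K^m}.$$
*Then $\operatorname{diam}U\le\frac12$, and $G$ is at most $C_0\lambda^{cm}$-to-one on $U$.*

*Proof.* Since $f$ is finite and open, $(x,y)\mapsto\operatorname{dist}(x,f^{-1}(y))$ is continuous. Łojasiewicz's inequality bounds it by $C\operatorname{dist}(f(x),y)^{1/M}$, with $M\ge2$. Fibres have at most $d^k$ points, so every connected set $U'$ satisfies $\operatorname{diam}U'\le C(\operatorname{diam}f(U'))^{1/M}$. The same holds for $h$, with an exponent $M_h$. Iterating,
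$$\operatorname{diam}f^i(U)\le C(\operatorname{diam}G(U))^{1/(M_hM^m)}\qquad(0\le i\le m), \tag{7}$$
with $C$ independent of $m$.

Put $e=\lfloor\lambda^{cN}\rfloor$. Let $\Gamma$ be the closure of the set of tuples $(x_0,\dots,x_e)$ of distinct points having the same image under $f^N$. If a tuple in $\Gamma$ has all its entries equal, then $\kappa_N(x_0)>e$, so $f^N(x_0)\in E_c$. Hence on $\Gamma$ some power of $\operatorname{dist}(f^N(x_0),E_c)$ is at most $C\max_i\operatorname{dist}(x_0,x_i)$. Consequently there is $M'$ such that, for $0<\delta'\le\frac12$,
$$\operatorname{dist}(f^N(x'),E_c)\ge\delta'\ \Longrightarrow\ f^N\text{ is at most $e$-to-one on }B(x',\delta'^{M'}). \tag{8}$$

Since $f(E_c)=E_c$, we have $\operatorname{dist}(f^i(x),E_c)\ge L^{-m}\delta$ for $0\le i\le m$. Take $K=\max(2M,d)$. For $C_0$ large, the right side of (7) is smaller than both $\frac12$ and $(L^{-m}\delta)^{M'}$. By (8), $f^N$ is at most $e$-to-one on $f^{iN}(U)$ whenever $(i+1)N\le m$. So $f^m$ is at most $d^{kN}\lambda^{cm}$-to-one on $U$. Composing with $h$ contributes a constant factor. ∎

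In the next estimate, the local degree $\lambda^{cm}$ enters only through its $c$-th root $\lambda^m$, which is exponentially smaller than $d^m$.

**Proposition 5.** *Let $1\le c\le s\le k$, and let $A$ be algebraic with $\dim A\le s-c$. There is $C_1\ge1$ such that, for all $m\ge1$ and all effective $s$-dimensional cycles $Y$,*
$$\int_Y\exp\Big(\frac{a_A\circ f^m}{C_1\lambda^m}-C_1K^m\,a_{E_c}\circ f^m\Big)\,\omega^s\le\deg Y.$$

*Proof.* We may assume that $Y$ is a subvariety. For $\rho\in(0,1]$ and $\delta\in(0,\frac12]$, put
$$\Sigma=\{x:\operatorname{dist}(f^m(x),A)\le\rho,\ \operatorname{dist}(f^m(x),E_c)\ge\delta\}.$$
Constants below are independent of $m,\delta,\rho,Y$. We prove
$$\int_{Y\cap\Sigma}\omega^s\le\delta^{-CK^m}\rho^{1/(C\lambda^m)}\deg Y. \tag{9}$$

This suffices. Indeed, apply (9) with $\rho=e^{1-i}$ and $\delta=e^{-j}$ to the set where $\lfloor a_A\circ f^m\rfloor=i$ and $\lfloor a_{E_c}\circ f^m\rfloor=j$. Summing over $i,j\ge1$ bounds the integral in the proposition by $C'\lambda^me^{-(C_1-C)K^m}\deg Y$ for large $C_1$. This is at most $\deg Y$ once $C_1$ is large enough.

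Call a quantity *moderate* if it is at most $\delta^{-CK^m}$ for some constant $C$. Constants and exponentials in $m$ are moderate, and so are products of boundedly many moderate quantities.

**Step 1: localization.** Take $k-s+c$ general forms of the same large degree vanishing on $A$, and $s-c+1$ further general forms of that degree. They have no common zero. So they define a finite morphism $h$ mapping $A$ into a linear space $\Pi$ of dimension $s-c$. Let $L_h\ge1$ be a Lipschitz constant for $h$. Put
$$G=h\circ f^m,\qquad\eta=\tfrac12\delta^{C_0K^m},\qquad\kappa=C_0\lambda^{cm}.$$
If $L_h\rho>\eta/100$, then $1/\rho$ is moderate and (9) is trivial. Assume the contrary.

Cover $\Sigma$ by a moderate number of balls $Q$ of radius $\eta/(100L_hL^m)$, with centres $x_0\in\Sigma$. Fix one of them. Take unitary affine coordinates $z$ centred at $x_0$. Take unitary affine coordinates
$$w=(w',w'')\in\mathbb C^{s-c}\times\mathbb C^{k-s+c}$$
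centred at the point of $\Pi$ nearest to $G(x_0)$, with $\Pi=\{w''=0\}$. Write $G=(G',G'')$. Then $|G|\le\eta/25$ on $Q$, and $|G''|\le2L_h\rho$ on $Q\cap\Sigma$.

Let $U$ be the component of $\{|G|<\eta\}$ containing $Q$. By Lemma 4, $\overline U\subset\{|z|<1\}$, and the proper map $G:U\to\{|w|<\eta\}$ has degree at most $\kappa$.

**Step 2: perturbation.** Choose $s$ of the coordinates $z_i$, and split them as $(z',z'')\in\mathbb C^{s-c}\times\mathbb C^c$. For $\zeta\in\mathbb C$ with $|\zeta|=\eta/8$, put
$$G_\zeta=(G'+\zeta z',\,G''),\qquad\Xi_\zeta=(G'+\zeta z',\,z'').$$
These maps take values in $\mathbb C^k$ and $\mathbb C^s$ respectively. We have $|G_\zeta-G|<\eta/8$ on $\overline U$, and $|G|=\eta$ on $\partial U$. By Rouché's theorem,
$$G_\zeta:\ U_\zeta:=U\cap\{|G_\zeta|<\eta/2\}\longrightarrow\{|w|<\eta/2\}$$
is proper of degree at most $\kappa$. Also $|G_\zeta|<\eta/4$ on $Q$.

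**Step 3: the set $\Xi_\zeta(Q\cap\Sigma)$ is small.** Fix $w_0'$ with $|w_0'|<\eta/4$, and put $o=(w_0',0)$. The fibre scheme of $G_\zeta|_{U_\zeta}$ over $o$ has length at most $\kappa$. Let $D=\lfloor\kappa^{1/c}\rfloor\le C_0\lambda^m$. Since $(D+1)^c>\kappa$, some nonzero polynomial $P(z'')$, of degree at most $D$ in each variable, vanishes on this scheme. Normalize it so that its maximum modulus on the closed unit polydisc is 1.

The function
$$\varphi(w)=\max\{\log|P(z''(x))|:x\in U_\zeta,\ G_\zeta(x)=w\}$$
is psh and nonpositive. Since $P$ lies in the ideal of the fibre, $\varphi(w)\le\log|w-o|+O(1)$ near $o$. The Schwarz lemma gives $\varphi(w)\le\log(4|w-o|/\eta)$ for $|w-o|<\eta/4$. Therefore
$$(w_0',z'')\in\Xi_\zeta(Q\cap\Sigma)\ \Longrightarrow\ |P(z'')|\le8L_h\rho/\eta.$$

The function $v=(cD)^{-1}\log|P|$ has maximum 0 on the closed unit polydisc and satisfies $v\le\log^+\max_i|z_i''|$. Such psh functions form a compact family. Hörmander's uniform exponential estimate gives $\int_{\mathbb D^c}e^{-\alpha v}\le C$, with $\alpha>0$ and $C$ depending only on $c$. So the slice of $\Xi_\zeta(Q\cap\Sigma)$ over $w_0'$ has volume at most $C(8L_h\rho/\eta)^{\alpha/(cD)}$. By Fubini's theorem,
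$$\operatorname{vol}\Xi_\zeta(Q\cap\Sigma)\le(\text{moderate})\cdot\rho^{1/(C\lambda^m)}.$$

**Step 4: return to $Y$.** The components of $\Xi_\zeta$ are rational functions of degree at most $Cd^m$. By Bézout's theorem, each fibre of $\Xi_\zeta|_{Y\cap Q}$ has at most $(Cd^m)^s\deg Y$ isolated points. For a holomorphic $s$-form $\xi$, write $|\xi|^2$ for the associated positive measure on $Y$. The area formula gives
$$\int_{Y\cap Q\cap\Sigma}|d\Xi_{\zeta,1}\wedge\dots\wedge d\Xi_{\zeta,s}|^2\le(\text{moderate})\cdot\rho^{1/(C\lambda^m)}\deg Y.$$

The $s$-form in this integral is a polynomial in $\zeta$, and its coefficient of $\zeta^{s-c}$ is $dz'\wedge dz''$. By Parseval's identity, the mean of its square over $|\zeta|=\eta/8$ is at least $(\eta/8)^{2(s-c)}|dz'\wedge dz''|^2$. So a bound of the same form holds for $|dz'\wedge dz''|^2$.

On $Y\cap Q$, the measure $\omega^s$ is at most a constant times the sum of these measures over all choices of $s$ coordinates. Summing over those choices and over the balls $Q$ proves (9). ∎

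## 5. Deforming the subvariety

Let $V$ be irreducible of codimension $p$, and put $s=k-p+1$. Constants may now depend on $V$.

Cycles are pulled back with multiplicities. Put $f^n_*\varphi(y)=\sum_{f^n(x)=y}\kappa_n(x)\varphi(x)$. For an effective $s$-cycle $Y$ and a Borel function $\varphi\ge0$,
$$\deg f^{n*}Y=d^{(p-1)n}\deg Y,\qquad\int_{f^{n*}Y}\varphi\,f^{n*}\omega^s=\int_Y(f^n_*\varphi)\,\omega^s. \tag{10}$$

Fix a probability measure $\beta$ on the $(k+1)\times(k+1)$ complex matrices, with smooth density and compact support in $\{\|B\|<\frac12\}$. Take it invariant under multiplication by scalars of modulus 1. Let $W_B\subset\mathbb P^k\times\mathbb P^1$ be the closure of
$$\{((\mathrm{Id}+tB)y,\,t):y\in V,\ \det(\mathrm{Id}+tB)\ne0\}.$$
Let $Y_B$ be the push-forward of this $s$-cycle to $\mathbb P^k$. The map $(y,t)\mapsto(\mathrm{Id}+tB)y$ has bidegree $(1,1)$, so $\deg Y_B\le s\deg V$. Define
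$$\mu_n=d^{-(p-1)n}\int[f^{n*}Y_B]\wedge\omega^s\,d\beta(B).$$
By (10), these positive measures all have the same finite mass.

**Lemma 6.** *For every $C^2$ test form $\Phi$,*
$$\big|\langle d^{-pn}f^{n*}[V]-(\deg V)T^p,\Phi\rangle\big|\le Cd^{-n}\Big(1+\int a_V\circ f^n\,d\mu_n\Big)\|\Phi\|_{C^2}.$$

*Proof.* Put $W_{B,n}=(f^n\times\mathrm{id})^*W_B$. Flat pull-back commutes with proper push-forward and with slicing. So $W_{B,n}$ projects to the cycle $f^{n*}Y_B$, and its slice at any $|t|\le1$ is $f^{n*}[(\mathrm{Id}+tB)V]$.

Apply the Lelong–Poincaré formula to $\log|1-\zeta/t|$ on $W_{B,n}$, and average over $|\zeta|=1$. This gives
$$\int_0^{2\pi}\langle f^{n*}[(\mathrm{Id}+e^{i\vartheta}B)V]-f^{n*}[V],\Phi\rangle\frac{d\vartheta}{2\pi}=\int_{W_{B,n}}\log^+\frac1{|t|}\;dd^c\Phi.$$
For $(x,t)\in W_{B,n}$ with $|t|\le1$, we have $\operatorname{dist}(f^n(x),V)\le C|t|$. Hence $\log^+(1/|t|)\le Ca_V(f^n(x))$.

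Let $\Omega=\int[(\mathrm{Id}+B)V]\,d\beta(B)$. This is a smooth closed form of mass $\deg V$. Pull-back commutes with this average: the two currents agree away from the preimage of the critical values, and neither charges that hypersurface. Integrating in $B$ therefore gives
$$d^{-pn}|\langle f^{n*}\Omega-f^{n*}[V],\Phi\rangle|\le Cd^{-n}\|\Phi\|_{C^2}\int a_V\circ f^n\,d\mu_n.$$

Finally, every smooth $(p-1,p-1)$-form $R$ satisfies $|\langle f^{n*}dd^cR,\Phi\rangle|\le C_Rd^{(p-1)n}\|\Phi\|_{C^2}$. Apply this to the $dd^c$-exact forms $\Omega-(\deg V)\omega^p$ and $d^{-p}f^*\omega^p-\omega^p$. Summing a geometric series gives
$$|\langle d^{-pn}f^{n*}\Omega-(\deg V)T^p,\Phi\rangle|\le Cd^{-n}\|\Phi\|_{C^2}.\qquad∎$$

**Lemma 7.** *There is $C$ such that every $\omega$-psh function $u$ with $\sup u=0$ satisfies*
$$\int|u|\circ f^i\,d\mu_n\le Cd^i\qquad(0\le i\le n).$$

*Proof.* First let $n=0$. Choose a smooth projective model $M$ of the space of triples $(y,t,B)$ on which both $\Psi(y,t,B)=(\mathrm{Id}+tB)y$ and the projection to the compactified matrix space are morphisms. Then $\mu_0$ is the image under $\Psi$ of the smooth measure $\Psi^*\omega^s\wedge\beta$. Since $\Psi$ is surjective, $u\circ\Psi$ is $\Psi^*\omega$-psh with supremum 0. Such functions are bounded in $L^1(M)$. This proves the case $n=0$.

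In general, write $\omega_n=d^{-n}f^{n*}\omega=\omega+dd^cg_n$, where $g_n\to g$ uniformly and $T=\omega+dd^cg$. For an effective $l$-cycle $Y$ and an $\omega$-psh function $w$, we have
$$\int_Yw\,\omega^l=\int_Yw\,\omega_n^l+O(\deg Y), \tag{11}$$
uniformly in $w,n,Y$, where both sides may be $-\infty$. Indeed, for smooth $w$ the difference of the integrals is $-\sum_{j<l}\int_Yg_n\,dd^cw\wedge\omega^j\wedge\omega_n^{l-1-j}$. Writing $dd^cw=(\omega+dd^cw)-\omega$ bounds it by $2l\|g_n\|_\infty\deg Y$. The general case follows by decreasing approximation.

Put $\Lambda=d^{-k}f_*$. Apply (11) on $f^{n*}Y_B$ to the $\omega$-psh function $d^{-i}u\circ f^i+g_i$, and then use (10). We obtain
$$\int|u|\circ f^i\,d\mu_n\le Cd^i+\int|\Lambda^{n-i}u|\,d\mu_0.$$

It remains to bound the last integral uniformly. Since $f_*T=d^{k-1}T$, the function
$$u_j=\Lambda^j(u-g)+d^{-j}g$$
is $\omega$-psh, and $u_j-\Lambda^ju$ is uniformly bounded. So $u_j$ is uniformly bounded above. By (11) on $\mathbb P^k$,
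$$\int(\Lambda^ju)\,\omega^k=\int u\,\omega_j^k\ge-C.$$
Hence $\sup u_j$ is also uniformly bounded below. The case $n=0$ now gives $\int|\Lambda^ju|\,d\mu_0\le C$. ∎

For a proper algebraic set $A$, put
$$\alpha_i(A)=\sup_{n\ge i}\int a_A\circ f^i\,d\mu_n.$$
Lemma 7, applied to the logarithm of a form vanishing on $A$, shows that this is finite. Also $\alpha_i(\emptyset)$ is bounded in $i$.

**Proposition 8.** *Let $1\le c\le s$ and $\dim A\le s-c$. There is $C$ such that*
$$\alpha_i(A)\le C(\lambda K)^m\,\alpha_i(A\cap E_c)+C\lambda^md^{i-m}\qquad(1\le m\le i).$$

*Proof.* Fix $n\ge i$ and put $j=i-m$. Let $\varphi$ be the exponent in Proposition 5. Applying that proposition to the cycles $(f^{n-j})^*Y_B$ gives $\int e^\varphi\,d\mu_{n-j}\le C$.

Let $u$ be the $\omega$-psh potential of the normalized critical divisor, with $\sup u=0$. The least singular value of $Df$ is at least a constant times the norm of its determinant. So $f^*\omega\ge e^{b(u-1)}\omega$ for some $b>0$. Hence, on every $s$-dimensional subvariety,
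$$f^{j*}\omega^s\ge e^{-H}\omega^s,\qquad H=sb\sum_{l<j}(1-u\circ f^l)\ge0.$$
Lemma 7 gives $\int H\,d\mu_n\le Cd^j$. By (10),
$$\int e^{\varphi\circ f^j-H}\,d\mu_n\le d^{sj}\int e^\varphi\,d\mu_{n-j}\le Cd^{sj}.$$
Since $t\le e^t$ for real $t$,
$$\max(\varphi\circ f^j,0)\le H+sj\log d+d^{-sj}e^{\varphi\circ f^j-H}.$$
Thus $R=C_1\lambda^m\max(\varphi\circ f^j,0)$ satisfies $\int R\,d\mu_n\le C\lambda^md^j$. By the definition of $\varphi$,
$$a_A\circ f^i\le C_1^2(\lambda K)^m\,a_{E_c}\circ f^i+R\qquad\mu_n\text{-a.e.}$$
The coefficient is at least 1 and $R\ge0$. So the inequality remains true with $a_{E_c}$ replaced by $\min(a_A,a_{E_c})$. Apply (2) and integrate. ∎

## 6. Proof of Theorem B

We may assume that $V$ is irreducible. Put $A_0=V$ and $A_c=V\cap E_c$ for $1\le c\le s$. The sets $E_c$ decrease, so $(*)$ gives
$$\dim A_{c-1}\le s-c,\qquad A_{c-1}\cap E_c=A_c,\qquad A_s=\emptyset.$$

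We show by descending induction on $c$ that $\alpha_n(A_c)\le C(\theta_cd)^n$, where $\theta_c<1$ depends only on $f$ and $s$. For $c=s$, take $\theta_s=1/d$.

Suppose that the bound holds for some $c\ge1$. Choose $\varepsilon\in(0,1)$ with $(dK)^\varepsilon\theta_c\le1$, and put $m=\lceil\varepsilon n\rceil$. Proposition 8 gives
$$\alpha_n(A_{c-1})\le C(\lambda/d)^md^n\big((dK)^m\theta_c^n+1\big)\le C'(\lambda/d)^{\varepsilon n}d^n.$$
So we may take $\theta_{c-1}=(\lambda/d)^\varepsilon$.

Thus $\alpha_n(V)\le C(\theta_0d)^n$. Lemma 6 completes the proof, with $\theta$ the largest of the values $\theta_0$ for $s=1,\dots,k$. ∎

## 7. Proof of Theorem C

Here $p=k-1$ and $s=2$, and we may assume that $V$ is irreducible. The hypothesis says that $V$ lies in no totally invariant hypersurface and avoids all totally invariant subvarieties of codimension at least 2.

**Step 1: reduction to $V\not\subset E_1$.** Write $f^{m*}[V]=V'+V''$, where $V''$ collects the components contained in $E_1$. Each component $Z$ of $f^{-m}(V)$ satisfies $d^m\deg Z=\deg(f^m|_Z)\deg V$. Lemma 1(c), applied at a general point of $V$, therefore gives
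$$\deg V''\le\varepsilon_md^{pm}\deg V.$$
The components of $V'$ satisfy the hypothesis of the theorem and do not lie in $E_1$. Suppose that (1) holds for them. Then every limit of $d^{-pn}f^{n*}[V]$ differs from $(\deg V)T^p$ by a difference of two positive currents, each of mass at most $\varepsilon_m\deg V$. Letting $m\to\infty$ gives (1) for $V$. So we may assume that $V\not\subset E_1$.

**Step 2: points outside $E_2$.** Let $x\notin E_2$. Proposition 8 with $A=\{x\}$ and $c=2$ gives $\limsup_n d^{-n}\alpha_n(\{x\})\le C(\lambda/d)^m$ for every $m$. Hence $\alpha_n(\{x\})=o(d^n)$.

**Step 3: points of $V$.** Let $y\in V$ and fix $m$. By Lemma 1(c), the part of the fibre scheme $f^{-m}(y)$ supported in $E_2$ has length at most $\varepsilon_md^{km}$. Put $D=\lceil k\varepsilon_m^{1/k}d^m\rceil$. Since $\binom{D+k}{k}>\varepsilon_md^{km}$, some nonzero form $P$ of degree $D$ vanishes on this part of the scheme. Scale $P$ so that the $\omega$-psh function $u=D^{-1}\log(|P(X)|/|X|^D)$ has supremum 0.

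There is a constant $M$, depending on $m$, such that
$$a_{\{y\}}\circ f^m\le D|u|+M\sum_{x\in f^{-m}(y)\setminus E_2}a_{\{x\}}+M.$$
Near a fibre point in $E_2$, this holds because $P$ lies in the ideal of the fibre. Near the other fibre points it is Łojasiewicz's inequality. Elsewhere the left side is bounded.

Compose with $f^{n-m}$ and integrate. Lemma 7 and Step 2 give
$$\limsup_n d^{-n}\alpha_n(\{y\})\le CDd^{-m},$$
with $C$ independent of $m$. The right side tends to 0 as $m\to\infty$. So $\alpha_n(\{y\})=o(d^n)$.

**Step 4: conclusion.** The set $V\cap E_1$ is finite, so $\alpha_n(V\cap E_1)=o(d^n)$ by Step 3. Proposition 8 with $A=V$ and $c=1$ gives $\limsup_n d^{-n}\alpha_n(V)\le C(\lambda/d)^m$ for every $m$. Hence $\alpha_n(V)=o(d^n)$, and Lemma 6 gives (1).

On $\mathbb P^3$, the remaining cases $p=1$ and $p=3$ of (II) are proved in [DS2] and [DS1]. ∎
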